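\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
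\DeclareMathOperator{\id}{id}

\title[Finite images of smooth germs]{Finite images of smooth germs are quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture that a normal complex singularity which is the image of a smooth germ under a finite map is a quotient singularity. More generally, let $S$ be a complete regular local ring with separably closed residue field, finite over a normal complete local subring $R$, and suppose that the degree of the extension is a unit. Then $R$ is the ring of invariants of a finite group acting on a regular ring between $R$ and $S$. This holds in every dimension and in equal or mixed characteristic. As a consequence, the normal images of complex projective spaces are exactly the quotients of weighted projective spaces by finite groups.
\end{abstract}

\maketitle

\tableofcontents

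\section{Strategy for recognising rings of invariants}\label{strategy}

Kropholler, Mohseni Rajaei and Segal \cite{KRS} identify a subring of a polynomial ring with a ring of invariants by checking integrality, the field of fractions and normality. Galois theory takes care of the field. Their decisive step is to examine the subring on two open sets which together contain every point of codimension one, and to let a regular sequence carry the conclusion across the remaining locus.

Our problem is similar, but no group is given. Suppose only that a regular local ring $S$ is finite over a normal ring $R$. We proceed as follows.
\begin{itemize}
\item Use Galois theory to find a ring $T$ between $R$ and $S$ and a finite group $G$ with $R=T^G$.
\item Compare the conjugates of $S$ over $T$ in codimension one, where they are linked by inertia groups.
\item Use a regular sequence to carry the comparison to the closed point, and deduce that $T$ is regular.
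\end{itemize}
The work lies in the last step. In \cite[Proposition 1.1]{KRS} the goal is unique factorization and a sequence of length two is enough. Our goal is regularity. We need a sequence of length $\dim S$, and we must enlarge the rings involved to make it regular. Our criterion is the next proposition, in which $S$ acts on $\End_T(S)$ by $(a\varphi)(s)=a\varphi(s)$.

\begin{proposition}\label{criterion}
Let $T\subseteq S$ be a finite extension of Noetherian local rings, where $S$ is regular with maximal ideal $\m$. Suppose that there is a $T$-linear map $\pi:S\to T$ which, viewed as an endomorphism of $S$, satisfies
$$\id_S-\pi\in\m\End_T(S).$$
Then $S$ is free over $T$, and $T$ is regular.
\end{proposition}

\begin{proof}
Let $\kappa$ be the residue field of $T$ and put $M=\Tor_1^T(\kappa,S)$. This is a finitely generated $S$-module, and the action of $S$ extends to an action of the ring $\End_T(S)$. Since $\pi$ factors through $T$, it acts on $M$ as zero. Write $\id_S-\pi=\sum a_j\varphi_j$ with $a_j\in\m$ and $\varphi_j\in\End_T(S)$. Then every $z\in M$ satisfies $z=\sum a_j\varphi_j(z)\in\m M$, so $M=0$ by Nakayama's lemma. Hence $S$ is free over $T$. Regularity descends along flat local homomorphisms \cite[Theorem 23.7]{Matsumura}.
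\end{proof}

\section{Introduction}

A \emph{quotient singularity} is a germ isomorphic to $(\C^n/G,0)$ for a finite subgroup $G$ of $GL_n(\C)$. It is normal, and it is the image of a smooth germ under a finite map. A conjecture associated with Gurjar and with Koll\'ar asserts the converse: \emph{if $(\C^n,0)\to(X,x)$ is finite and surjective and $X$ is normal, then $(X,x)$ is a quotient singularity}. See \cite[Chapter 2]{Kollar} and \cite{HM}. The difficulty is that the map need not be Galois, and its Galois closure may be very singular.

For $n=2$ the statement is a theorem of Brieskorn \cite{Brieskorn}. It rests on Mumford's theorem \cite{Mumford} that a normal surface germ with simply connected link is smooth, which has no analogue in higher dimensions. In general $X$ is known to share many properties of quotient singularities. It is rational \cite{Boutot} and log terminal \cite{Schoutens}, and topological restrictions on images of affine space were found by Gurjar \cite{Gurjar} and Kumar \cite{Kumar}. To our knowledge the conjecture has remained open in every dimension $n\ge3$.

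We prove it for all $n$, together with its analogues in positive and mixed characteristic. Sections \ref{inertia} and \ref{vanishing} record the theorems that we quote and Section \ref{definitions} fixes notation. Readers who know this material can begin with the results in \S\ref{results}. The proof of the main theorem occupies \S\S\ref{socle}--\ref{final}.

\section{Inertia groups and purity}\label{inertia}

A finite extension $B\subseteq B'$ of Noetherian normal domains is \emph{\'etale in codimension one} if it is \'etale at every height one prime of $B'$.

Let $\Gamma$ be a finite group of automorphisms of a Noetherian normal domain $A$ which is finite over $A^\Gamma$. The \emph{inertia group} of a prime $P$ of $A$ is
$$I_P=\{\sigma\in\Gamma;\ \sigma(a)-a\in P\text{ for all }a\in A\}.$$
We use the following standard fact of ramification theory \cite[Chapter X]{Raynaud}.

\begin{lemma}\label{ramification}
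Let $\Gamma_1\subseteq\Gamma_2$ be subgroups of $\Gamma$. Then $A^{\Gamma_2}\subseteq A^{\Gamma_1}$ is \'etale in codimension one if and only if $I_P\cap\Gamma_2\subseteq\Gamma_1$ for every height one prime $P$ of $A$.
\end{lemma}

We also need the purity theorems \cite[Expos\'e X, Th\'eor\`eme 3.4]{SGA2}, in the following form. The second case is used only for Corollary \ref{ci}.

\begin{theorem}[Zariski--Nagata, Grothendieck]\label{purity}
Let $B\subseteq B'$ be a finite extension of Noetherian normal domains which is \'etale in codimension one. Suppose that $B$ is regular, or that $B$ is a local complete intersection which is regular in codimension two. Then $B'$ is \'etale over $B$.
\end{theorem}

\section{Two vanishing theorems}\label{vanishing}

Let $(B,\n)$ be a complete Noetherian local domain. A system of parameters of $B$ need not be a regular sequence. There are two ways to repair this, depending on the residue characteristic.

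Write $B^+$ for the integral closure of $B$ in an algebraic closure of $\Frac B$. It is the union of finite extension domains of $B$. Each of these is local, so $B^+$ is local.

\begin{theorem}[Hochster--Huneke, Bhatt]\label{plus}
If $B/\n$ has positive characteristic, then $H^i_\n(B^+)=0$ for $i<\dim B$.
\end{theorem}

This is proved in \cite{HH92} in equal characteristic and in \cite[Theorem 5.1]{Bhatt} in mixed characteristic. Normalizing $B$ does not change $B^+$, so $B$ need not be normal.

A \emph{resolution} of an integral scheme is a proper birational morphism onto it from a regular integral scheme.

\begin{theorem}[Hironaka, Grauert--Riemenschneider, Murayama]\label{GR}
Suppose that $B$ contains $\Q$. Every integral scheme of finite type over $B$ has a resolution. If $Y\to\Spec B$ is a resolution, then
$$H^i_\n\bigl(\RG(Y,\OO_Y)\bigr)=0\qquad\text{for }i<\dim B.$$
\end{theorem}

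For resolutions see \cite{Hironaka,Temkin}. The displayed statement is dual to the vanishing of the higher direct images of $\omega_Y$. That vanishing is due to Grauert and Riemenschneider \cite{GR} for complex varieties, and to Murayama \cite[Theorem A]{Murayama} in the generality stated here.

\section{Definitions}\label{definitions}

Throughout the proof, $R\subseteq S$ is a finite extension of complete Noetherian local domains such that
\begin{itemize}
\item $R$ is normal;
\item $S$ is regular of dimension $n\ge1$, with maximal ideal $\m$ and separably closed residue field $k$;
\item the \emph{degree} $d=[\Frac S:\Frac R]$ is a unit in $R$.
\end{itemize}
The last condition is automatic if $R$ contains $\Q$. It implies that the field extension is separable.

\begin{definition}\label{def T}
Let $L$ be a Galois closure of $\Frac S$ over $\Frac R$, with group $\Gamma$, and let $A$ be the integral closure of $R$ in $L$.
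\begin{enumerate}
\item $\Delta$ is the subgroup of $\Gamma$ which fixes $S$ pointwise.
\item $W$ is the subgroup of $\Gamma$ generated by the inertia groups of the height one primes of $A$.
\item $T=A^W$ and $G=\Gamma/W$.
\end{enumerate}
\end{definition}

The subgroup $W$ is normal because $\Gamma$ permutes the height one primes. The rings $A$ and $T$ are normal domains finite over $R$, so they are complete and local. By normality $R=A^\Gamma$ and $S=A^\Delta$.

\begin{lemma}\label{galois}
We have $\Delta\subseteq W$, so that $R\subseteq T\subseteq S$. Moreover:
\begin{enumerate}
\item $G=\Aut_R(T)$, $R=T^G$ and $d=|G|\cdot[W:\Delta]$;
\item $T$ is the largest normal ring between $R$ and $S$ which is \'etale in codimension one over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each height one prime $P$ of $A$ we have $I_P\cap\Delta\subseteq W\cap\Delta$. By Lemma \ref{ramification} and Theorem \ref{purity}, the domain $A^{W\cap\Delta}$ is finite and \'etale over the regular ring $S$. As $S$ is complete with separably closed residue field, it follows that $A^{W\cap\Delta}=S$. Thus $W\cap\Delta=\Delta$, and (1) follows by Galois theory.

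A normal ring between $R$ and $S$ has the form $A^{\Gamma_1}$ with $\Delta\subseteq\Gamma_1\subseteq\Gamma$. By Lemma \ref{ramification} it is \'etale in codimension one over $R$ exactly when $W\subseteq\Gamma_1$. This proves (2).
\end{proof}

\section{Statement of Results}\label{results}

\begin{theorem}\label{main}
Let $R\subseteq S$ be a finite extension of complete Noetherian local domains of positive dimension. Suppose that $R$ is normal, that $S$ is regular with separably closed residue field, and that the degree $d$ is a unit in $R$. Let $T$ be the largest normal ring between $R$ and $S$ which is \'etale in codimension one over $R$. Then $T$ is regular, $S$ is free over $T$, and
$$R=T^G,$$
where $G=\Aut_R(T)$ is a finite group whose order divides $d$.
\end{theorem}

We draw the consequences first. Suppose that $R$ contains a coefficient field $k$ of $S$, and let $\n$ be the maximal ideal of $T$. Since $|G|$ is invertible, the surjection $\n\to\n/\n^2$ has a $G$-equivariant $k$-linear section. Hence $T=k[[y_1,\dots,y_n]]$ with $G$ acting linearly on the variables.

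\begin{corollary}\label{analytic}
Let $(\C^n,0)\to(X,x)$ be a finite surjective map of complex analytic germs, with $X$ normal. Then $(X,x)\cong(\C^n/G,0)$ for a finite subgroup $G$ of $GL_n(\C)$ whose order divides the degree of the map.
\end{corollary}

\begin{proof}
Analytic local rings are excellent, so the completion of $\OO_{X,x}$ is normal. Completion does not change the degree. By Theorem \ref{main} and the remark above, $(X,x)$ and $(\C^n/G,0)$ have isomorphic completed local rings for a suitable $G$. By Artin's approximation theorem \cite{Artin}, analytic germs which are formally isomorphic are isomorphic.
\end{proof}

A variety over an algebraically closed field $k$ of characteristic zero \emph{has quotient singularities} if its completed local ring at each closed point has the form $k[[y_1,\dots,y_n]]^G$ with $G$ finite. This property descends along finite surjections and, more generally, along equidimensional ones.

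\begin{corollary}\label{equidim}
Let $f:Y\to X$ be a surjective morphism of irreducible varieties over an algebraically closed field $k$ of characteristic zero, all of whose fibres have dimension $\dim Y-\dim X$. If $Y$ has quotient singularities and $X$ is normal, then $X$ has quotient singularities.
\end{corollary}

\begin{proof}
Put $n=\dim X$ and $N=\dim Y$. We may assume that $n\ge1$. Let $x\in X$ be a closed point and choose a closed point $y$ over it. The ring $R=\widehat\OO_{X,x}$ is a normal domain, and $\widehat\OO_{Y,y}$ has a finite extension $S'=k[[y_1,\dots,y_N]]$.

The ring $S'/\m_RS'$ has dimension $N-n$. Since $k$ is infinite, it has a system of parameters consisting of $N-n$ independent linear forms in the $y_i$. Let $S$ be the quotient of $S'$ by these forms. Then $S$ is regular of dimension $n$, and $S/\m_RS$ is finite dimensional over $k$. By completeness $S$ is finite over $R$. The map $R\to S$ is injective because $R$ is a domain of dimension $n$. Now apply Theorem \ref{main}.
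\end{proof}

This applies, for instance, to the normal base of a Lagrangian fibration of a projective hyperk\"ahler manifold, since such fibrations are equidimensional \cite{Matsushita}. That is the setting in which the conjecture appears in \cite{HM}.

The graded version returns us to \S\ref{strategy}. When the degree is invertible, integrality and normality alone force a graded subring of a polynomial ring to be a ring of invariants, although the group may act on a smaller polynomial ring.

\begin{corollary}\label{graded}
Let $S=k[x_1,\dots,x_n]$ be a polynomial ring over an algebraically closed field, with variables of positive degrees. Let $R$ be a normal graded subalgebra over which $S$ is finite, of degree invertible in $k$. Then there are a graded polynomial algebra $T$ with $R\subseteq T\subseteq S$ and a finite group $G$ of graded automorphisms of $T$, of order invertible in $k$, such that $R=T^G$.
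\end{corollary}

\begin{proof}
Theorem \ref{main} applies to the completions $\widehat R=\prod R_i\subseteq\widehat S=\prod S_i$. Let $T'$ and $G$ be the ring and group that it provides. The grading gives an action of $k^\times$ on $\widehat S$ which preserves $\widehat R$. By its maximality, $T'$ is preserved too. It is also closed in $\widehat S$, being an $\widehat R$-submodule. Since $k$ is infinite, it follows that $T'=\prod T_i$, where $T_i=T'\cap S_i$.

The graded algebra $T=\bigoplus T_i$ is finite over $R$ and has the regular completion $T'$. It is therefore a polynomial algebra on homogeneous generators. The group $k^\times$ acts by conjugation on the finite group $G=\Aut_{\widehat R}(T')$. This action is trivial because $k^\times$ is divisible. So $G$ preserves each $T_i$, and $T^G=\widehat R\cap T=R$.
\end{proof}

\begin{corollary}\label{projective}
Let $X$ be a normal complex projective variety of dimension $n\ge1$. There is a surjective morphism $\PP^n\to X$ if and only if $X$ is the quotient of a weighted projective space by a finite group.
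\end{corollary}

\begin{proof}
Weighted projective spaces are finite quotients of $\PP^n$, which gives one implication. For the other, let $f:\PP^n\to X$ be surjective and let $\mathcal L$ be very ample on $X$. Then $f^*\mathcal L\cong\OO(e)$ with $e>0$. Pulling back sections embeds the normal domain $R=\bigoplus_{j\ge0}H^0(X,\mathcal L^j)$ as a graded subalgebra of $S=\C[x_0,\dots,x_n]$. The sections of $\mathcal L$ have no common zero, so $S$ is finite over $R$. Corollary \ref{graded} gives $X=\Proj T^G=(\Proj T)/G$.
\end{proof}

\begin{corollary}\label{ci}
In Theorem \ref{main}, suppose that $R$ is a complete intersection and is regular in codimension two. Then $R$ is regular.
\end{corollary}

\begin{proof}
By Theorem \ref{purity}, the regular ring $T$ is \'etale over $R$.
\end{proof}

The hypothesis on the degree cannot be removed from Theorem \ref{main}, even for Galois extensions.

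\begin{example}\label{modular}The orthogonal groups over $\F_2$.\end{example}

Let $V$ be a non-singular quadratic space of dimension $2r+1\ge7$ over $\F_2$. By \cite[\S6]{KRS}, the ring of invariants of $O(V)$ has a presentation on $3r-1$ generators in which every relation has larger degree than every generator. Since $3r-1>2r+1$, it is not regular. Extend scalars to $\overline{\F}_2$ and complete. The group $O(V)$ is generated by transvections, and each of these lies in the inertia group of a hyperplane. So $W=\Gamma$, and $T=R$ is singular.

\section{Connection with work of Chevalley, Lazarsfeld, and Hochster and Huneke}

When $S$ is Galois over $R$, Theorem \ref{main} amounts to the classical fact that a reflection group of invertible order has regular invariants. Chevalley's proof \cite{Chevalley} combines averaging with the divided differences $s\mapsto(\sigma s-s)/\ell$, where $\sigma$ is a reflection in the hyperplane $\ell=0$. Proposition \ref{criterion} is a local form of his argument. Our task is to find divided differences when the reflections act only on the singular ring $A$. Linear groups of order divisible by the characteristic raise different questions, on which see Broer \cite{Broer} and Chen \cite{Chen}.

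The closest earlier result that we know in arbitrary dimension is Lazarsfeld's theorem \cite{Lazarsfeld} that a smooth image of $\PP^n$ of positive dimension is again $\PP^n$. His proof uses Mori's theory of rational curves. In algebraic terms it concerns graded subrings with an isolated singularity. Corollary \ref{projective} treats all normal images, and Theorem \ref{main} needs neither a grading nor a condition on the singular locus.

Two techniques from the study of the homological conjectures are essential below. Hochster and Huneke \cite{HH95} used compatible Cohen--Macaulay algebras over a ring and a quotient of it to prove the vanishing of maps of Tor. Roberts \cite{Roberts} used the complex $\RG(Y,\OO_Y)$ as a substitute for a Cohen--Macaulay module. Proposition \ref{retraction} is close in spirit to Ranganathan's strong direct summand conjecture, which also concerns a height one prime in a finite extension of a regular ring; see Ma \cite{Ma}.

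\section{How to understand the socle of top local cohomology}\label{socle}

For an $S$-module $M$ put $M^*=\Hom_S(M,S)$. We need a test for membership of $\m M^*$.

We work in the derived category $D^+(S)$ of complexes of $S$-modules with cohomology bounded below. No finite generation is assumed, and modules are regarded as complexes in degree zero.

\begin{definition}
For $C\in D^+(S)$ put
$$\overline C=H^0(k\Lotimes_SC),\qquad\Sigma(C)=\Hom_S\bigl(k,H^n_\m(C)\bigr).$$
We say that $C$ has \emph{depth at least $r$} if $H^i_\m(C)=0$ for all $i<r$.
\end{definition}

Both constructions are additive functors to $k$-vector spaces, and we write $\bar u$ and $\Sigma(u)$ for their values on a morphism $u$. If $M$ is a module, then $\overline M=M/\m M$.

\begin{lemma}\label{theta}
There is a natural $k$-linear map $\theta_C:\overline C\to\Sigma(C)$ which is an isomorphism whenever $C$ has depth at least $n$.
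\end{lemma}

\begin{proof}
Fix a regular sequence $x_1,\dots,x_n$ generating $\m$. Its Koszul complex is a self-dual free resolution of $k$, which gives a natural isomorphism $\overline C\cong\Ext^n_S(k,C)$. Since $k$ is $\m$-torsion, there is a natural spectral sequence
$$\Ext^a_S\bigl(k,H^b_\m(C)\bigr)\Longrightarrow\Ext^{a+b}_S(k,C).$$
Define $\theta_C$ to be the edge map $\Ext^n_S(k,C)\to\Hom_S(k,H^n_\m(C))$. If the rows with $b<n$ vanish, this map is an isomorphism.
\end{proof}

In particular $\Sigma(S)$ is one dimensional, with basis $\eta=\theta_S(1)$. For a module $M$, and for $\varphi\in M^*$ and $\xi\in\Sigma(M)$, define $\langle\varphi,\xi\rangle\in k$ by
$$\Sigma(\varphi)(\xi)=\langle\varphi,\xi\rangle\,\eta.$$

\begin{lemma}\label{duality}
If $M$ is finitely generated, this induces a perfect pairing of finite dimensional spaces
$$M^*/\m M^*\times\Sigma(M)\to k.$$
\end{lemma}

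\begin{proof}
Local duality over the regular ring $S$ says that the natural map
$$H^n_\m(M)\to\Hom_S\bigl(M^*,H^n_\m(S)\bigr)$$
is an isomorphism. Taking the elements killed by $\m$ on each side gives $\Sigma(M)\cong\Hom_k(M^*/\m M^*,k\eta)$.
\end{proof}

\section{Some complexes attached to the divisors of $A$}\label{complexes}

Lemma \ref{theta} cannot be applied directly to $A$ or to its ideals, whose depths may be small. The next lemma provides replacements.

\begin{lemma}\label{replacement}
There are a morphism $u:A\to C$ in $D^+(S)$, a $k$-linear map $\varepsilon:\overline C\to k$ and, for each height one prime $P$ of $A$, a commutative square
$$\begin{array}{ccc}
A&\stackrel{u}{\longrightarrow}&C\\[2pt]
\big\downarrow&&\big\downarrow\rlap{$\scriptstyle v_P$}\\[2pt]
A/P&\longrightarrow&C_P
\end{array}$$
in $D^+(S)$, whose left arrow is the quotient map, such that:
\begin{enumerate}
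\item $C$ has depth at least $n$, and each $C_P$ has depth at least $n-1$;
\item $\varepsilon(\bar u(1))=1$;
\item $\varepsilon$ vanishes on the kernel of $\bar v_P:\overline C\to\overline{C_P}$ for every $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete local domains are catenary, so $A/P$ has dimension $n-1$. In both $A$ and $A/P$, the radical of the ideal generated by $\m$ is the maximal ideal. We may therefore use $H^i_\m$ in the theorems of \S\ref{vanishing}.

\smallskip
\emph{Suppose that $k$ has positive characteristic.} Take $C=A^+$. For each $P$ choose a prime $P^+$ of $A^+$ lying over it and take $C_P=A^+/P^+$, with the obvious maps. The domain $A^+/P^+$ is integral over $A/P$, and every monic polynomial over it splits into linear factors. So it is isomorphic to $(A/P)^+$, and (1) follows from Theorem \ref{plus}.

Let $k'$ be the residue field of the local ring $A^+$. Define $\varepsilon$ as the residue map $A^+/\m A^+\to k'$ followed by a $k$-linear map $k'\to k$ which sends $1$ to $1$. Then (2) holds. The kernel of $\bar v_P$ is the image of $P^+$, and $P^+$ lies in the maximal ideal of $A^+$. This gives (3).

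\smallskip
\emph{Suppose that $k$ has characteristic zero.} Then $A$ contains $\Q$. Choose a resolution $Y\to\Spec A$. Since the localization $A_P$ is a discrete valuation ring, this morphism is an isomorphism over a neighbourhood of $P$. Let $Y_P$ be a resolution of the reduced closure of the point of $Y$ over $P$. Then $Y_P$ is a resolution of $\Spec A/P$, with a morphism to $Y$ over $\Spec A$. Take
$$C=\RG(Y,\OO_Y),\qquad C_P=\RG(Y_P,\OO_{Y_P}),$$
with the maps given by pulling back functions. Theorem \ref{GR} gives (1).

Let $Z$ be the closed fibre of $Y\to\Spec A$ with its reduced structure. It is proper over $k$. It is connected by Zariski's main theorem, because $A$ is normal. Hence $k'=H^0(Z,\OO_Z)$ is a field. The target of the restriction map $C\to\RG(Z,\OO_Z)$ is a complex of $k$-vector spaces. By adjunction we obtain $k\Lotimes_SC\to\RG(Z,\OO_Z)$, and in degree zero this is a $k$-linear map
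$$\varepsilon':\overline C\to k',\qquad\varepsilon'(\bar u(1))=1.$$
Define $\varepsilon$ by following $\varepsilon'$ with a $k$-linear map $k'\to k$ which sends $1$ to $1$. Then (2) holds.

For (3), choose a point $y$ of $Y_P$ over the closed point of $\Spec A/P$, with residue field $\kappa(y)$. The morphism $\Spec\kappa(y)\to Y$ factors through $Z$ as well as through $Y_P$. So the two composites
$$\overline C\stackrel{\varepsilon'}{\longrightarrow}k'\longrightarrow\kappa(y)
\qquad\text{and}\qquad
\overline C\stackrel{\bar v_P}{\longrightarrow}\overline{C_P}\longrightarrow\kappa(y)$$
are equal, both being obtained by adjunction from the evaluation map $C\to\kappa(y)$. The homomorphism of fields $k'\to\kappa(y)$ is injective. Therefore $\varepsilon'$ vanishes on the kernel of $\bar v_P$, and so does $\varepsilon$.
\end{proof}

\section{The construction of a retraction}

\begin{proposition}\label{retraction}
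There is an $S$-linear map $\rho:A\to S$ with $\rho(1)=1$ such that
$$\rho|_P\in\m\Hom_S(P,S)$$
for every height one prime $P$ of $A$.
\end{proposition}

If $P$ is free over $S$, the condition says only that $\rho(P)\subseteq\m$. This is always the case when $n\le2$. In higher dimensions $P$ need not be free, and the condition is stronger.

\begin{proof}
Take the data of Lemma \ref{replacement}. By Lemma \ref{theta} the map $\theta_C$ is invertible, so we can define a linear functional
$$\lambda=\varepsilon\circ\theta_C^{-1}\circ\Sigma(u):\Sigma(A)\to k.$$
By Lemma \ref{duality} there is $\rho\in A^*$ with $\langle\rho,\xi\rangle=\lambda(\xi)$ for all $\xi\in\Sigma(A)$.

First consider $\xi=\theta_A(1)$. Naturality of $\theta$ with respect to $u$ gives $\lambda(\xi)=\varepsilon(\bar u(1))=1$. Naturality with respect to $\rho$ shows that $\langle\rho,\xi\rangle$ is the residue class of $\rho(1)$. Thus $\rho(1)$ is a unit.

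Now fix $P$ and let $i:P\to A$ be the inclusion. Complete $v_P$ to a distinguished triangle
$$F\stackrel{j}{\longrightarrow}C\stackrel{v_P}{\longrightarrow}C_P\longrightarrow F[1].$$
The exact sequences
$$H^{r-1}_\m(C_P)\to H^r_\m(F)\to H^r_\m(C)$$
and Lemma \ref{replacement}(1) show that $F$ has depth at least $n$. So $\theta_F$ is invertible. The square of Lemma \ref{replacement} extends to a morphism from the triangle $P\to A\to A/P\to P[1]$ to the triangle above. This provides $w:P\to F$ with $j\circ w=u\circ i$. Hence
$$\lambda\circ\Sigma(i)
=\varepsilon\circ\theta_C^{-1}\circ\Sigma(j)\circ\Sigma(w)
=\varepsilon\circ\bar\jmath\circ\theta_F^{-1}\circ\Sigma(w).$$
Since $v_P\circ j=0$, Lemma \ref{replacement}(3) gives $\varepsilon\circ\bar\jmath=0$. Therefore
$$\langle\rho|_P,\xi\rangle=\lambda\bigl(\Sigma(i)(\xi)\bigr)=0\qquad\text{for all }\xi\in\Sigma(P).$$
Lemma \ref{duality}, applied to $P$, shows that $\rho|_P\in\m P^*$. Dividing $\rho$ by the unit $\rho(1)$ completes the proof.
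\end{proof}

\section{The regularity of $T$}\label{final}

Put $E=\End_T(S)$ and fix $\rho$ as in Proposition \ref{retraction}. An element $\gamma$ of $W$ need not preserve $S$, but we can use $\rho$ to return to $S$. Define
$$\varphi_\gamma:S\to S,\qquad\varphi_\gamma(s)=\rho(\gamma s).$$
Both $\gamma$ and $\rho$ are $T$-linear, so $\varphi_\gamma\in E$.

\begin{lemma}\label{congruence}
For every $\gamma\in W$ we have $\varphi_\gamma\equiv\id_S$ modulo $\m E$.
\end{lemma}

\begin{proof}
Since $\rho$ is $S$-linear and $\rho(1)=1$, we have $\varphi_1=\id_S$. Every element of $W$ is a product of elements of inertia groups of height one primes. It is therefore enough to show that $\varphi_{\sigma\gamma}-\varphi_\gamma\in\m E$ whenever $\gamma\in W$, $P$ has height one and $\sigma\in I_P$.

By Proposition \ref{retraction} we can write $\rho|_P=\sum_ja_j\psi_j$ with $a_j\in\m$ and $\psi_j\in\Hom_S(P,S)$. For $s\in S$, the element $\sigma\gamma s-\gamma s$ lies in $P$ by the definition of $I_P$. So the formula
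$$\delta_j(s)=\psi_j(\sigma\gamma s-\gamma s)$$
defines elements $\delta_j$ of $E$. These are the required divided differences: they satisfy
$$\varphi_{\sigma\gamma}-\varphi_\gamma=\sum_ja_j\delta_j\in\m E.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{galois}, the ring $T$ of the theorem exists and is the ring $A^W$ of Definition \ref{def T}. The same lemma shows that $R=T^G$ and that $|G|$ divides $d$.

Let $\gamma_1,\dots,\gamma_e$ represent the left cosets of $\Delta$ in $W$. The integer $e$ divides $d$, so it is a unit in $T$. The trace
$$\Tr(s)=\gamma_1s+\dots+\gamma_es$$
is a $T$-linear map from $S=A^\Delta$ to $T=A^W$. Since $T\subseteq S$ and $\rho$ is the identity on $S$, Lemma \ref{congruence} gives
$$\Tr=\rho\circ\Tr=\varphi_{\gamma_1}+\dots+\varphi_{\gamma_e}\equiv e\cdot\id_S\pmod{\m E}.$$
Thus $\pi=e^{-1}\Tr$ satisfies the hypothesis of Proposition \ref{criterion}. We conclude that $S$ is free over $T$ and that $T$ is regular.
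\end{proof}

\end{document}
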